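\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\FF{\mathcal{F}}
\def\ZZ{\mathcal{Z}}
\def\RR{\mathcal{R}}
\def\spincs{\mathfrak{s}}
\def\spinct{\mathfrak{t}}
\def\HFm{\operatorname{HF}^-}
\def\HFa{\widehat{\operatorname{HF}}}
\def\HFLa{\widehat{\operatorname{HFL}}}
\def\CZhat{\widehat{\mathcal{C}}_\Z}
\def\CZ{\mathcal{C}_\Z}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[Homology concordance and Heegaard Floer homology]{Homology concordance of knots determines Heegaard Floer homology}
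\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integer homology sphere $Y$ contains a knot $K$ such that, whenever $(Y,K)$ is homology concordant to $(Y',K')$, the Heegaard Floer homology of $Y$ is a direct summand of that of $Y'$. There are such knots for cobordisms of any prescribed genus as well. Consequently, the homology concordance classes of the knots in $Y$ determine $\HFm(Y)$. The knots are built by iterating cables of meridians along a surgery presentation of $Y$, and the proof rests on the filtered mapping cone formula.
\end{abstract}

\maketitle

\section{Introduction}

The mapping cone formula of Ozsv\'ath and Szab\'o \cite{rational}, with its filtered refinements by Hedden--Levine \cite{HL} and Zhou \cite{Zhou}, is the main source of computations for knots outside the three-sphere. Such knots can be very different from knots in $S^3$, even up to concordance. After Akbulut's solution of a conjecture of Zeeman \cite{Akbulut}, Levine \cite{Levine} found a knot in the boundary of a contractible manifold that is not homology concordant to any knot in $S^3$. The quotient $\CZhat/\CZ$ of the homology concordance group by the knots in $S^3$ was then shown to be infinitely generated \cite{HLL}, to have infinite rank \cite{ZhouRank}, and to have a $\Z^\infty$ summand \cite{DHST}. Using cables of the knot meridian, Zhou \cite{Zhou} realized such a summand in a single manifold, and Hom--Stoffregen--Zhou \cite{HSZ} produced knots of arbitrarily large PL genus.

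In these works the ambient manifold is chosen so that a computation can be carried out. The concordance class of the knot then records some feature of the Floer homology of that manifold, such as a lower bound on the order of its $U$--torsion. This raises a general question. Given an arbitrary homology sphere, how much of it is remembered by the concordance classes of its knots? We show that a single knot can remember all of its Heegaard Floer homology.

\subsection{Applications}
We work in the smooth category and over $\F=\Z/2$. Knots $K\subset Y$ and $K'\subset Y'$ in integer homology spheres are \emph{homology concordant} if they cobound an annulus in a homology cobordism from $Y$ to $Y'$.

\begin{theorem}\label{thm: summand}
Let $Y$ be an integer homology sphere and let $g\ge 0$. There is a knot $K\subset Y$ with the following property. Suppose $W$ is a homology cobordism from $Y$ to $Y'$ in which $K$ and some knot in $Y'$ cobound a connected oriented surface of genus at most $g$. Then
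\[
F_W\colon \operatorname{HF}^\circ(Y)\to \operatorname{HF}^\circ(Y')
\]
is the inclusion of a direct summand, for every flavor of Heegaard Floer homology.
\end{theorem}

Daemi, Lidman, Vela-Vick and Wong \cite{DLVW} proved the same conclusion when $W$ has no $3$-handles. Every knot in $Y$ extends to an annulus across such a cobordism, by general position. Theorem \ref{thm: summand} therefore contains their Heegaard Floer theorem for integer homology cobordisms between homology spheres. It replaces the hypothesis on handles by a hypothesis on one knot, chosen before $W$.

\begin{corollary}\label{cor: determine}
Let $Y$ and $Y'$ be integer homology spheres. If every knot in $Y$ is homology concordant to a knot in $Y'$, then $\HFm(Y)$ is a direct summand of $\HFm(Y')$. If the two manifolds contain the same homology concordance classes of knots, then $\HFm(Y)\cong\HFm(Y')$ as graded $\F[U]$--modules. Moreover,
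\[
\dim\HFa(Y)=\max_{K\subset Y}\ \min_{(Y'',K'')\sim (Y,K)}\dim\HFa(Y''),
\]
where $\sim$ denotes homology concordance.
\end{corollary}

For instance, suppose $Y$ bounds a homology ball and is not an $L$--space. Then the sets of classes in $\CZhat/\CZ$ represented by knots in $Y$, in $Y\#Y$, in $Y\#Y\#Y$, and so on, increase strictly. The special case $Y'=S^3$ of Theorem \ref{thm: summand} shows that the phenomena of \cite{Akbulut,Levine,HSZ} occur in every such $Y$.

\begin{corollary}\label{cor: PL}
Let $Y$ be an integer homology sphere that is not an $L$--space. For every $g$, some knot in $Y$ bounds no oriented PL surface of genus at most $g$ in any homology ball with boundary $Y$.
\end{corollary}

\begin{remark}
The proof produces no concordance homomorphisms. In particular, it does not decide whether the boundary of a contractible manifold carries a $\Z^\infty$ summand of $\CZhat/\CZ$, as asked in \cite{Zhou}.
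\end{remark}

\subsection{Statement of the main theorem}
Let $K$ be a knot in a rational homology sphere $Y$, and view its knot Floer complex as $\operatorname{CF}^-(Y,\spincs)$ with the Alexander filtration. An \emph{endomorphism} is an $\F[U]$--linear chain map of Maslov degree zero. It is \emph{local} if it induces an isomorphism on homology after $U$ is inverted. It has \emph{shift at most $e$} if it raises the filtration by at most $e$.

\begin{definition}
The knot $K$ is \emph{rigid} if, for every $\spincs$, every local endomorphism of shift at most $1$ induces an isomorphism on $\HFm(Y,\spincs)$.
\end{definition}

\begin{theorem}\label{thm: main}
Every rational homology sphere contains a rigid knot.
\end{theorem}

Every knot in an $L$--space is rigid. A theorem of Agol \cite{Agol} lets us reach any $Y$ from $L$--spaces by a sequence of surgeries, so the task is to carry rigidity through one surgery.

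The mapping cone of a surgery is a zigzag whose terms are Floer complexes of manifolds treated earlier in the induction. Two cables of the meridian, placed side by side with opposite orientations, pull these terms far apart in the Alexander filtration. An endomorphism then acts on each term, and it suffices to show that each of these actions is local. This can fail, because part of the zigzag may be folded onto the rest.

A further cable of the meridian orders the terms in the opposite way and forbids the folding, but it leaves us with a two-component link. The main technical step, Proposition \ref{prop: merge}, turns this link into a knot that retains enough of both filtrations.

Several ideas are borrowed. Cables of the meridian and their effect on the mapping cone come from Truong \cite{Truong} and Zhou \cite{Zhou}. That a cable with large framing spreads out the filtration of its companion goes back to Hedden \cite{Hedden}. Local self-maps were studied by Hendricks--Hom--Lidman \cite{HHL}, and doubling a cobordism to prove injectivity is the method of \cite{ZemkeRibbon,DLVW}. For knots in $S^3$ that are minimal in their concordance class in a similar sense, see \cite{Lobb}.

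\subsection*{Organization}
Section \ref{sec: prelim} fixes conventions and recalls the surgery formula. Section \ref{sec: cone} studies the mapping cone in the presence of cables of the meridian. Section \ref{sec: operations} constructs two operations, stretching and merging. In Section \ref{sec: step} we carry rigidity through a single surgery, and in Section \ref{sec: proof} we prove Theorem \ref{thm: main}. The applications are proved in Section \ref{sec: applications}.

\section{Preliminaries on link Floer complexes}\label{sec: prelim}

\subsection{Conventions}
All three-manifolds are oriented rational homology spheres, links are oriented, and linking numbers are rational. For a link $L=L_1\cup\dots\cup L_n$ in $Y$, let $C(Y,L,\spincs)$ be the minus version of the link Floer complex \cite{OSlinks}, with one pair of basepoints on each component. It is free over $\F[U_1,\dots,U_n]$, with a Maslov grading $M$ and a filtration $A_i$ for each component. The variable $U_i$ lowers $M$ by $2$ and $A_i$ by $1$. We often index variables and filtrations by the name of the component. A statement in which $\spincs$ is omitted is meant for all $\spincs$.

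We normalize $M$ so that the highest non-torsion homology class has degree $0$. We take $A_i$ to be the symmetric Alexander grading minus $\frac12\lk(L_i,L-L_i)$. Its values lie in a coset of $\Z$, whose elements we call \emph{levels}. A \emph{sublevel complex} is one of the form $C\{A_i\le\sigma\}$, possibly with several inequalities.

We use reduced models, so that the \emph{generators} form a basis of $\HFLa$. A \emph{basis element} is a monomial times a generator. The \emph{size} of the complex is the largest value of $|M|$ or $|A_i|$ on a generator. We need the following standard facts \cite{OSlinks,MO,ZemkeLink}.

\begin{itemize}
\item[(F1)] Forgetting $A_i$ gives a complex that is filtered homotopy equivalent, over the other variables, to $C(Y,L-L_i)$. Adding a split unknot $O$ to $L$ gives the cone of $U_O+U_1$ on $C(Y,L)[U_O]$, with $A_O=0$ on all generators.
\item[(F2)] The actions of $U_i$ and $U_j$ are homotopic, by a homotopy that is linear over all the variables and raises no filtration. Thus a system of sublevel complexes is a system of $\F[U]$--complexes which, up to quasi-isomorphism, does not depend on which variable is called $U$.
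\item[(F3)] A connected sum along one component corresponds to the tensor product over the variable of that component. Reversing the orientation of $Y$ dualizes the complex, up to shifts that vanish for knots.
\end{itemize}

By (F3), a knot is rigid in $Y$ if and only if it is rigid in $-Y$.

\begin{lemma}\label{lem: band}
Let $K$ be a knot obtained from a three-component link $L$ by attaching two oriented bands, and let $L'$ be a possibly empty link disjoint from $L$ and the bands. Filter $C(Y,L\cup L')$ by the sum of the three filtrations of $L$, plus a suitable constant. There are $\F[U]$--linear chain maps
\[
\phi\colon C(Y,K\cup L')\to C(Y,L\cup L'),\qquad \psi\colon C(Y,L\cup L')\to C(Y,K\cup L')
\]
of degree $0$ and shift at most $2$, preserving the filtrations of $L'$. Both composites are homotopic to the identity by homotopies of shift at most $4$. Here $U$ may be the variable of any one component of $L$.
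\end{lemma}

\begin{proof}
Attach one band at a time. The links before and after have Heegaard diagrams with the same curves and $w$ basepoints. The diagrams differ only in that two $z$ basepoints occupy one or the other pair of opposite quadrants at an intersection point $x$. This is the local picture of \cite[Section 3]{OSskein}. The underlying complexes are equal.

For any domain, the two sums of multiplicities differ by the contribution of its corner at $x$. So the two filtrations differ by a constant, plus or minus the indicator function of the generators containing $x$. Finally, the extra pair of basepoints on the fused component is removed by a filtered homotopy equivalence over the remaining variables.
\end{proof}

For a complex $C$, let $C_{\ge -D}$ be its quotient by the part in degrees less than $-D$. It has the same homology as $C$ in degrees greater than $-D$.

\begin{definition}
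Let $D$ be even. A knot complex $C$ is \emph{$(D,e)$--rigid} if $H_*(C)$ has no torsion in degrees at most $4-D$, and the following holds. Every endomorphism of $C_{\ge -D}$ of shift at most $e$ that is nonzero on $H_{2-D}$ induces an isomorphism on homology in all degrees greater than $-D$.
\end{definition}

This property is invariant under filtered homotopy equivalence, since chain maps descend to the truncations.

\subsection{The surgery formula}
We use the following form of the mapping cone formula. Without the link $L$ it is due to Ozsv\'ath--Szab\'o \cite{rational}, and for a meridian or its cables to Hedden--Levine \cite{HL} and Zhou \cite{Zhou}. For a general link it is Zemke's sublink surgery formula \cite[Sections 9 and 10]{ZemkeGeneral}, which builds on \cite{MO}.

\begin{theorem}\label{thm: cone}
Let $J\cup L$ be a link in $Y_1$. Give the knot $J$ a framing with self-linking number $-\kappa<0$, and let $Y$ be the result of surgery on $J$. The pairs $(\spincs,s)$, where $\spincs\in\Spin^c(Y_1)$ and $s$ is a level of $A_J$ in $\spincs$, are partitioned into sequences $(\spincs_j,s_j)_{j\in\Z}$, one for each $\spinct\in\Spin^c(Y)$, with $s_j=s_0+j\kappa$ and $-\kappa<s_0\le0$. Put
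\[
B_j=C(Y_1,J\cup L,\spincs_j),\qquad E_j=B_j\{A_J\le s_j\}.
\]
Then $C(Y,L,\spinct)$ is graded and filtered homotopy equivalent, over the variables of $L$, to the cone $X$ of
\[
v+h\colon \bigoplus_j E_j\to\bigoplus_j B_j .
\]
Here $v\colon E_j\to B_j$ is the inclusion. The map $h\colon E_j\to B_{j-1}$ is the natural map to the direct limit of
\[
B_j\{A_J\le s_j\}\xrightarrow{U_J}B_j\{A_J\le s_j-1\}\xrightarrow{U_J}\cdots,
\]
followed by a filtered homotopy equivalence. On $B_j$ and $E_j$, the filtration $A_i$ is shifted by $j\lk(J,L_i)$ plus a constant independent of $j$. The grading is shifted by $m_j$ on $B_j$ and by $m_j+1$ on $E_j$, where
\begin{equation}\label{eq: mj}
m_j-m_{j-1}=-2s_j+d(Y_1,\spincs_j)-d(Y_1,\spincs_{j-1}).
\end{equation}
\end{theorem}

Since $\kappa>0$, the cone is finite-dimensional in each degree, and no completion is needed. We call the $B_j$ and $E_j$ the \emph{cells} of $X$. Two consequences will be used often.

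\begin{itemize}
\item[(S1)] The map $v$ is a filtered quasi-isomorphism if all generators have $A_J\le s_j$, and $h$ is one if all generators have $A_J\ge s_j$. If some filtrations of $L$ are forgotten, then by (F1) it suffices to check this with those components deleted.
\item[(S2)] Both maps are quasi-isomorphisms after $U$ is inverted. So a homogeneous cycle $\sum x_j$ with $x_j\in B_j$ is non-torsion in $H_*(X)$ exactly when an odd number of the $x_j$ are non-torsion.
\end{itemize}

\section{The mapping cone and cables of the meridian}\label{sec: cone}

\subsection{The position of the cells}
Take the connected sum of $J$ with one component of the positive torus link $T_{2,2a}$, and call the other component $P_+$. It is a cable of the meridian of $J$, with $\lk(J,P_+)=a$. Do the same elsewhere on $J$ with $T_{2,2b}$, and reverse the orientation of the new component. This gives a \emph{reversed cable} $P_-$ with $\lk(J,P_-)=-b$. Write $P=P_+\cup P_-$ and $A_P=A_{P_+}+A_{P_-}$. A component is omitted when its parameter is zero.

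The link Floer homology of these torus links is computed in \cite[Section 12]{OSlinks}. In our normalization their generators satisfy
\begin{equation}\label{eq: torus}
\begin{aligned}
M&=A_J+A_{P_+}, & A_{P_+}&\le 0, & M&\le 0 &&\text{for } P_+,\\
M&=A_J+A_{P_-}-b, & A_{P_-}&\le b, & M&\le 1 &&\text{for } P_-.
\end{aligned}
\end{equation}

Let $X$ be the cone of Theorem \ref{thm: cone} for the link $L\cup P$. For $E_j$ we use the tensor product model from (F3). Once $J$ is forgotten, every cable of its meridian is a split unknot. So for $B_j$ we use the model from (F1), in which the filtrations of these unknots vanish on generators. We drop the overall constants in the filtrations unless they are mentioned.

\begin{lemma}\label{lem: cells}
Suppose that $\mu^{-1}\le\kappa\le\mu$, that $C(Y_1,J)$ has size at most $\mu$, and that the generators of $C(Y_1,J\cup L)$ satisfy
\begin{equation}\label{eq: mu}
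M\le\mu,\qquad M-A_J\le\mu .
\end{equation}
There is a constant $c$, depending only on $\mu$, such that $X$ is supported in degrees at most $c$ and
\[
-c(1+j^2)\le m_j\le c-j^2/c .
\]
For each $D$ there are constants $p(D)$ and $w(D)$, depending only on $\mu$ and $D$, such that every basis element of $X$ of degree at least $-D$ satisfies the following.
\begin{enumerate}
\item It lies in a cell with $|j|\le p(D)$.
\item Each variable of $L\cup P$ occurs in it with exponent at most $w(D)$.
\item The number $A_P-(a-b)j$ lies in $[-w(D),0]$ if the cell is $B_j$, and in $[b-w(D),b]$ if the cell is $E_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two Maslov gradings of a generator of $C(Y_1,J)$ differ by $2A_J$. So the difference of correction terms in \eqref{eq: mj} is at most $2\mu$ in absolute value, and $m_j=m_0-\kappa j^2+O(|j|)$. By \eqref{eq: torus} and \eqref{eq: mu}, the cells of index $j$ are supported in degrees at most $m_j+\mu+2$. The highest non-torsion class of $X$ has degree $0$, and $B_0$ supplies one of degree $m_0$. Hence $m_0$ is bounded. This gives $c$, and (1) and (2) follow.

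For (3), we work before the shifts. In $B_j$ the generators have $A_P=0$, so (2) applies. In $E_j$, \eqref{eq: torus} and \eqref{eq: mu} give
\[
A_P\le b,\qquad M\le A_J+A_P-b+\mu\le s_j+A_P-b+\mu .
\]
The inequalities before the last hold on generators and are preserved by multiplication by any variable. Since $s_j$ is bounded and $M$ is bounded below, $b-A_P$ is bounded.
\end{proof}

\subsection{The filtered large surgery formula}
Let $K\cup L$ be a link in $Y$, where $K$ is a knot and $L$ may be empty. Let $Y_1$ be the surgery on $K$ along a framing with self-linking number $N\ge 2$. Let $J\subset Y_1$ be the dual knot, oriented so that $K$ is a meridian of $J$ with linking number $1$. Then $Y$ is a surgery on $J$ with $\kappa=1/N$.

Let $X$ be the cone for $K\cup L\cup P$, and let $X_j$ be the subcomplex formed by the cells of index at most $j$. Put $\FF_\sigma=X\{A_K\le\sigma\}$. Let $\sigma_j=\sigma_0+j$ be the shift of $A_K$ on the cells of index $j$, including the overall constant.

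\begin{lemma}\label{lem: telescope}
Suppose $|A_J|\le 3/4$ on the generators of $C(Y_1,J\cup L)$.
\begin{enumerate}
\item If $-1<s_j\le0$, the inclusions $B_j\subset X_j\subset\FF_{\sigma_j}$ are quasi-isomorphisms, and they remain so on every sublevel complex for the filtrations of $L$.
\item If $C(Y,K)$ has size at most $S$, these $\sigma_j$ include every level $\sigma$ with $|\sigma|\le N/4-S-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The filtration $A_P$ plays no role, so we may delete $P$ when examining $v$ and $h$. The inclusion $X_j\subset \FF_{\sigma_j}$ follows from \eqref{eq: torus} with $a=1$. The quotient $X_j/B_j$ is filtered by the cones of $h\colon E_i\to B_{i-1}$ with $i\le j$. Since $s_i\le0$, every generator has $A_J>s_i-1$, and hence $A_J\ge s_i$. These cones are acyclic by (S1).

The quotient $\FF_{\sigma_j}/X_j$ is filtered by the cones of $v\colon E_i\to B_i$ with $i>j$, each restricted to $\{A_K\le\sigma\}$ for some $\sigma\le-1$ before the shift. The Hopf link complex has generators $x_{0},x_{1},x_{2},x_{3}$ with $(A_J,A_K)$ equal to $(0,0)$, $(0,-1)$, $(-1,0)$, $(-1,-1)$, and
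\[
\partial x_1=U_Kx_0+x_3,\qquad \partial x_2=U_Jx_0+x_3 .
\]
On $\{A_K\le\sigma\}$, its associated graded complex for $A_J$ is acyclic at level $0$, so it has homology only at levels at most $-1$. After tensoring with $C(Y_1,J\cup L)$, there is homology only at negative levels. The cone of $v$ is assembled from the levels at least $s_i+1$, and $s_i+1>0$. So it is acyclic. Both arguments respect the filtrations of $L$, which proves (1).

Say there is a \emph{jump} at $\sigma$ if the highest non-torsion class of $\FF_\sigma$ has larger degree than that of $\FF_{\sigma-1}$. There is a jump at each $\sigma\le-S$, and none at $\sigma>S$. If $-1/4<s_j\le0$, all generators have $A_J=s_j$. Then $v$ is a quasi-isomorphism, and there is no jump at $\sigma_j$. If $-1+\kappa<s_j<-3/4$, all generators have $A_J=s_j+1$. Then $v$ is $U$ times a quasi-isomorphism, and there is a jump at $\sigma_j$. Each case covers at least $N/4-2$ consecutive values of $j$, and (2) follows.
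\end{proof}

In particular, up to shifts, every complex $C(Y_1,L,\spincs)$ is equivalent to a sublevel complex $C(Y,K\cup L,\spinct)\{A_K\le\sigma\}$, and every $\sigma$ in the range of (2) occurs.

\subsection{Families}
The induction treats all large surgeries on a link at once. A \emph{family} $\ZZ$ is given by a manifold $Z$ and a possibly empty framed link $\Lambda\subset Z$. Its \emph{members} are the surgeries on $\Lambda$ with coefficients $n_i\in\Z\cup\{\infty\}$. A statement holds for \emph{almost all} members if it holds whenever all $|n_i|$ are large enough. A \emph{link in $\ZZ$} is a link in $Z-\Lambda$, regarded as a link in each member. Almost all members are rational homology spheres, and linking numbers in them converge to those in $Z$.

\begin{lemma}\label{lem: family}
Let $K\cup L$ be a link in a family, where $K$ is a knot.
\begin{enumerate}
\item There is $N_0$ such that, in almost all members, the hypothesis of Lemma \ref{lem: telescope} holds for all $N\ge N_0$.
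\item The size of $C(Y,K\cup L)$ is bounded over almost all members $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a member $Y$, let $\zeta$ be the rational cohomology class on the exterior of $K\cup L$ that is $1$ on the meridian of $K$ and $0$ on the other meridians. Its restriction to the exterior of $K\cup L\cup\Lambda$ converges as the $|n_i|$ grow. Capping off dual surfaces shows that its Thurston norm $x(\zeta)$ is bounded.

By \cite[Theorem 1.1]{Ni}, the symmetric Alexander grading for $K$ is at most $(1+x(\zeta))/2$ in absolute value on generators. The corresponding class for the dual knot is $\zeta/N$, which gives the bound $(1+x(\zeta)/N)/2$. Also $\lk(J,L)=O(1/N)$. This proves (1). Applied to each component in turn, it also bounds the levels in (2).

We bound the Maslov gradings by induction on the number of components of $\Lambda$, for all links at once. Write $L'=K\cup L$, and let $\Lambda_1$ be one component of $\Lambda$. The members with $n_1=\infty$ are covered by induction.

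For $n_1\gg0$, part (1) and Lemma \ref{lem: telescope} identify the complex of $L'$ with a sublevel complex $C'\{A_{\Lambda_1}\le\sigma\}$. Here $C'$ is a complex of $\Lambda_1\cup L'$, of bounded size by induction. This sublevel complex is free, with generators in a bounded range of degrees. Set the variables of $L'$ to zero and pass to the associated graded complex. The result is a finitely generated free complex over $\F[U_{\Lambda_1}]$ that computes $\HFLa(L')$. By (F2), $U_{\Lambda_1}$ acts as zero on its homology, so the homology lies in the same bounded range of degrees. The case $n_1\ll0$ follows by duality.
\end{proof}

From now on, when a family is given, all constants are uniform over almost all of its members and over all spin$^c$ structures.

\section{Stretching and merging}\label{sec: operations}

Write $V$ for the inclusion of one sublevel complex into the next, and for the induced map on homology. The first lemma recovers a filtered map from a map of sublevel complexes. It is the reason that shift $1$ appears in the definition of rigidity.

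\begin{lemma}\label{lem: rectify}
Given $S$, the following holds for all large $D$. Let $C$ be a knot complex of size at most $S$, with sublevel complexes $\FF_\sigma$. Let $(Q_\sigma)_{|\sigma|\le S+3}$ be an increasing sequence of $\F[U]$--complexes that is quasi-isomorphic, as a sequence, to $(\FF_\sigma)$. Let $f_\sigma$ be compatible endomorphisms of the truncations $(Q_\sigma)_{\ge-D}$. Then $C$ has an endomorphism $g$ of shift at most $1$ such that
\[
g_*=V\circ (f_\sigma)_*\colon H_*(\FF_\sigma)\to H_*(\FF_{\sigma+1})
\]
for $|\sigma|\le S+3$, in degrees greater than $-D$.
\end{lemma}

\begin{proof}
Let $R_0=\F[U,V]$ and $R=\F[T,V]$, with $U=TV$. The sum $\RR=\bigoplus_\sigma\FF_\sigma$ is a finitely generated free complex over $R$, where $T\colon \FF_\sigma\to\FF_{\sigma-1}$ is multiplication by $U$. Let $\RR'$ be its part with $\sigma\ge-S-3$.

The mapping telescope of the $\FF_\sigma$ with $|\sigma|\le S+3$ is a finite free resolution of $\RR'$ over $R_0$. Its generators have degrees bounded in terms of $S$. Extend $Q_\sigma$ constantly to large $\sigma$. If $D$ is large, a chain map from this resolution to the truncation of $\bigoplus Q_\sigma$ lifts uniquely to $\bigoplus Q_\sigma$. So the $f_\sigma$ define an endomorphism $f$ of $\RR'$ in the derived category of $R_0$. For $\sigma\le-S$, the map $T\colon\FF_\sigma\to\FF_{\sigma-1}$ is an isomorphism, under which $V$ becomes $U$. Thus $\RR$ is obtained from $\RR'$ by an exact functor, and $f$ extends to $\RR$.

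Since $R=R_0[T]/(TV-U)$ and $V(T-T')$ is not a zero divisor,
\[
R\otimes^{\mathbf L}_{R_0}R=R\otimes_{R_0}R=\F[T,T',V]/\big(V(T-T')\big).
\]
By adjunction, $f$ gives a morphism $R\otimes_{R_0}\RR\to\RR$ in the derived category of $R$. The map $x\mapsto V\otimes x$ from $\RR$ to $R\otimes_{R_0}\RR$ is $R$--linear, by the displayed relation. The composite is represented by an $R$--linear chain map, since $\RR$ is free over a polynomial ring. Over $R_0$ it equals $Vf$. It raises $\sigma$ by $1$, so setting $V=1$ gives $g$.
\end{proof}

The point of the next proposition is that $D$ and $c$ do not depend on $e$.

\begin{proposition}[Stretching]\label{prop: stretch}
Suppose a knot $K$ in a family is rigid in almost all members. There are constants $D$ and $c$ and, for each $e\ge0$, a knot $K_e$ in the family with the following property. In almost all members $Y$, the complex $C(Y,K_e)$ is $(D,e)$--rigid, and its sublevel complexes have no homology above degree $c$.
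\end{proposition}

\begin{proof}
Let $S$ bound the size of $C(Y,K)$. Fix a framing of $K$ so large that Lemma \ref{lem: telescope} applies to all levels $|\sigma|\le S+3$. Take $b=0$ and $K_e=P_+$, and let $X$ be the cone for $K\cup P_+$. By Lemma \ref{lem: family}, applied to the family obtained by surgery on $K$, Lemma \ref{lem: cells} applies with uniform constants. It provides $c$. Choose an even $D$ that is large enough for Lemma \ref{lem: rectify}, and such that $\HFm(Y)$ has no torsion in degrees at most $4-D$. Take $a>w(D)+e$.

In $X_{\ge-D}$ we then have
\[
X_j=\{A_P\le aj\}=\{A_P\le aj+e\}.
\]
So an endomorphism $f$ of $X_{\ge -D}$ of shift at most $e$ for $A_P$ preserves each $X_j$. Lemmas \ref{lem: telescope} and \ref{lem: rectify} give an endomorphism $g$ of $C(Y,K)$ of shift at most $1$ that agrees with $f$ on $\HFm(Y)$ in degrees greater than $-D$. If $f$ is nonzero on $H_{2-D}$, then $g$ is local, and so $g_*$ is an isomorphism.
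\end{proof}

For a two-component link $L_1\cup L_2\subset Y$, write
\[
H_\sigma=H_*\big(C(Y,L_1\cup L_2)\{A_{L_1}\le\sigma\}\big).
\]
By (F1), this is also the homology of a sublevel complex of $L_1$ alone. It is filtered by \emph{$L_2$--level}: a class has $L_2$--level at most $\rho$ if it has a representative with $A_{L_2}\le\rho$.

\begin{proposition}[Merging]\label{prop: merge}
Let $L_1\cup L_2$ be a two-component link in a family. There is a knot $K$ in the family for which the following holds in almost all members $Y$. Let $f$ be an endomorphism of $C(Y,K)$ of shift at most $1$. Then there is an endomorphism $g$ of $C(Y,L_1)$ of shift at most $1$, conjugate to $f$ on $\HFm(Y)$, such that for every level $\sigma$
\begin{equation}\label{eq: merge}
g_*=V\circ(F_\sigma+V\gamma_\sigma)\colon H_\sigma\to H_{\sigma+1}.
\end{equation}
Here $F_\sigma\colon H_\sigma\to H_\sigma$ and $\gamma_\sigma\colon H_\sigma\to H_{\sigma-1}$ are $\F[U]$--linear maps of degree $0$, and $F_\sigma$ raises the $L_2$--level by at most $5$.
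\end{proposition}

\begin{proof}
Let $S$ bound the sizes of $C(Y,L_1)$ and $C(Y,L_1\cup L_2)$. Fix a framing of $L_1$ so large that Lemma \ref{lem: telescope} applies, with $L=L_2$, to all $|\sigma|\le S+3$. Fix $D$ large in terms of $S$. Take $a=3b$, and let $K$ be obtained from $L_2\cup P_+\cup P_-$ by two bands.

Let $X$ be the cone for $L_1\cup L_2\cup P$, with $U=U_{L_2}$, and put $\alpha=A_P+A_{L_2}$. By Lemma \ref{lem: band} and (F1), $f$ transfers to an endomorphism of $X$ of shift at most $5$ for $\alpha$. We still call it $f$.

In degrees at least $-D$, Lemma \ref{lem: cells} shows that $\alpha$ is within a constant of $2bj$ on $B_j$, and of $2bj+b$ on $E_j$. The constant is independent of $b$. For large $b$, the cells therefore occupy ranges of $\alpha$ separated by more than $5$, in the order
\[
\cdots<B_{j-1}<E_{j-1}<B_j<E_j<\cdots .
\]
So on $X_{\ge-D}$, the map $f$ preserves each $X_j$. Lemmas \ref{lem: telescope} and \ref{lem: rectify} produce $g$. It agrees with $f$ on $\HFm(Y)$, which is generated in degrees greater than $-D$.

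The map $f$ also preserves $X_{j-1}\oplus B_j$, which is a direct sum of subcomplexes. Write its restriction to $B_j$ as $\gamma+F$, with $\gamma$ mapping to $X_{j-1}$ and $F$ to $B_j$. For $\sigma=\sigma_j$ with $|\sigma|\le S+2$, Lemma \ref{lem: telescope} identifies $H_*(B_j)$ with $H_\sigma$ and $H_*(X_{j-1})$ with $H_{\sigma-1}$. This gives \eqref{eq: merge} in degrees greater than $-D$. These modules have generators and relations in that range, so the maps and the identity extend to all degrees.

The cell $B_j$ is $C(Y_1,L_2,\spincs_j)$ with three split unknots added. Let $\iota$ be the inclusion of $C(Y_1,L_2,\spincs_j)$. Let $\pi$ be the retraction that sets the new variables equal to $U_{L_2}$ and kills the new generators. These maps are inverse on homology. They are filtered for $A_{L_2}$ on the smaller complex and $\alpha$ on the larger, up to the constant shift of the cell. So $\pi F\iota$ has shift at most $5$. By (F1) and Lemma \ref{lem: telescope}(1), $F_\sigma$ raises the $L_2$--level by at most $5$.

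For $\sigma>S+2$ the map $V$ is invertible, and we take $F_\sigma=0$. For $\sigma<-S-2$ we transport the maps by multiplication by powers of $U_{L_1}$. In this range, multiplication by $U_{L_1}$ is an isomorphism $H_{\sigma+1}\to H_\sigma$ that preserves $L_2$--levels and commutes with $g_*$ and $V$.
\end{proof}

\section{Rigidity and a single surgery}\label{sec: step}

Let $\ZZ$ be the family given by $(Z,\Lambda)$, and let $J$ be a framed knot in it with nonzero self-linking number in $Z$. Let $\ZZ'$ be the family given by $(Z,\Lambda\cup J)$. Let $\ZZ_J$ be the family given by $\Lambda$ in the result of surgery on $J$.

\begin{proposition}\label{prop: step}
If some knot in $\ZZ'$ is rigid in almost all members, then the same is true of $\ZZ_J$.
\end{proposition}

The proof occupies this section. After reversing all orientations if necessary, the self-linking number of $J$ is negative. Let $Y_1$ be a member of $\ZZ$, and let $Y$ be the corresponding member of $\ZZ_J$. The number $\kappa$ is bounded above and away from zero. The order in which the constants below are chosen matters.

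\subsection{Construction of the knot}
Apply Proposition \ref{prop: stretch} in $\ZZ'$ to obtain $D$, $c$ and the knots $K_e$. By Lemmas \ref{lem: telescope} and \ref{lem: family}, each complex
\begin{equation}\label{eq: As}
C(Y_1,J\cup K_e)\{A_J\le s\},
\end{equation}
filtered by $A_{K_e}$, is up to shifts the complex of $K_e$ in a very large surgery on $J$. It is therefore $(D,e)$--rigid, as is $C(Y_1,K_e)$.

We claim that \eqref{eq: mu} holds for $J\cup K_e$ with $\mu$ independent of $e$. The highest non-torsion class of \eqref{eq: As} depends only on $J$, and its degree is at most $\min(0,2s)$ plus a constant. By Proposition \ref{prop: stretch}, the homology of $\{A_J\le s,\ A_{K_e}\le\rho\}$ vanishes above degree $\min(0,2s)+c'$, with $c'$ independent of $e$. The Koszul resolution computes $\HFLa$ at level $(s,\rho)$ as an iterated cone of these sublevel complexes, at levels within $1$ of $(s,\rho)$ and with degree shifts at most $2$. So every generator satisfies $M\le\min(0,2A_J)+c'+4$, and the claim follows.

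Let $L_2$ be a further reversed cable of the meridian of $J$, with $\lk(J,L_2)=-q$. By \eqref{eq: torus}, adding it raises $\mu$ by at most $1$. Let $X$ be the cone for $K_e\cup L_2\cup P$. Lemma \ref{lem: cells} applies to $X$ with constants independent of $e$, $q$, $a$ and $b$. Make the following choices.

\begin{itemize}
\item Choose $D_0$ so that $\HFm(Y)$ has no torsion in degrees at most $-D_0$. Put $p_0=p(D_0+1)$.
\item Choose an even $D_1>D_0+2$ so that, for $|j|\le p_0$, the highest non-torsion classes of $B_j$ and $E_j$ have degree at least $D-D_1$ in $X$. These degrees are bounded in terms of $\mu$ and $p_0$. Put $p_1=\max(p_0,p(D_1))$.
\item Put $e=w(D_1)+5$ and $K_0=K_e$.
\end{itemize}

On $X$ take $U=U_{K_0}$, and set
\[
\alpha=A_{K_0}+A_P,\qquad \beta=A_{L_2},\qquad \ell=a-b+\lk(J,K_0).
\]
On the cells of index $j$, the filtration $\alpha$ is shifted by $\ell j$ and $\beta$ by $-qj$. There is a constant $r$, independent of $a$, $b$ and $q$, with two properties.

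\begin{itemize}
\item[(a)] In degrees at least $-D_1$, $\alpha$ is within $r$ of $\ell j$ on $B_j$, and within $r$ of $\ell j+b$ on $E_j$.
\item[(b)] For all $j$ and $\sigma$, the torsion of $H_*(B_j\{\alpha\le\sigma\})$ is killed by $U^r$, and the highest non-torsion class has degree within $r$ of
\[
h_j(\sigma)=m_j+2\min(0,\sigma-\ell j).
\]
\end{itemize}

Property (a) follows from Lemmas \ref{lem: cells} and \ref{lem: family}. For (b), apply Lemma \ref{lem: band} in $Y_1$ with trivial bands, to replace $B_j$ by $C(Y_1,K_0,\spincs_j)$. The sublevel complex of the latter at $\sigma$ is free over $\F[U]$, with generators at bounded distance from degree $2\min(0,\sigma)$.

From now on, $O(1)$ denotes a quantity bounded in terms of $r$ and the earlier constants. The remaining choices are as follows.

\begin{itemize}
\item Choose $a-b$ so that $\ell$ is large compared with $O(1)$.
\item Choose an interval $I$ of length large compared with $O(1)$. Place it below $\ell j$ for all $|j|\le p_1$, and for every $j$ that maximizes $m_j-2\ell j$. These $j$ are bounded in terms of $\ell$, by Lemma \ref{lem: cells}.
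\item Choose $D_2$ so that $-D_2$ lies below $-D_1$, and below all $h_j(\sigma)$ with $|j|\le p_1$ and $\sigma\in I$, by a margin large compared with $O(1)$.
\item Put $\sigma^*=\ell p_1+r+10$. Choose $b$ so large that $\alpha>\sigma^*+10$ on all basis elements of the $E_j$ of degree at least $-D_2$. This is possible by Lemma \ref{lem: cells}.
\item Choose $q>w(D_2)+5$.
\end{itemize}

Let $L_1$ be obtained from $K_0\cup P_+\cup P_-$ by two bands. Let $K$ be the knot that Proposition \ref{prop: merge} associates to $L_1\cup L_2$ in $\ZZ_J$. We show that $K$ is rigid.

\subsection{The action on the cells}
Let $f$ be a local endomorphism of $C(Y,K,\spinct)$ of shift at most $1$. Take $g$, $F_\sigma$ and $\gamma_\sigma$ from Proposition \ref{prop: merge}. Let $\phi$ and $\psi$ be the maps of Lemma \ref{lem: band} between $C(Y,L_1\cup L_2,\spinct)$ and $X$. We translate the levels of $L_1$ so that both have shift at most $2$ with respect to $\alpha$. This is harmless, because \eqref{eq: merge} holds at every level.

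Using (F1), put $\hat g=\phi g\psi$. It is a local endomorphism of $X$ of shift at most $5$ for $\alpha$. We must show that it induces an isomorphism on $H_*(X)$.

By (a), the cells of $X_{\ge-D_1}$ occupy ranges of $\alpha$ separated by more than $5$, in the order
\begin{equation}\label{eq: order}
B_{-p_1}<\dots<B_{p_1}<E_{-p_1}<\dots<E_{p_1}.
\end{equation}
So $\hat g$ preserves the initial segments of this list, which are subcomplexes. It induces an endomorphism of each truncated cell. On such a cell $A_P$ varies by at most $w(D_1)$. The induced endomorphism therefore has shift at most $e$ for $A_{K_0}$.

For $|j|\le p_0$, the group $H_{2-D_1}(B_j)$ is one-dimensional and is spanned by a non-torsion class. Let $\epsilon_j\in\F$ be the scalar by which the induced endomorphism acts on it.

\begin{lemma}\label{lem: anchor}
For $|j|\le p_0$ we have $\epsilon_j=1$.
\end{lemma}

\begin{proof}
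All classes below have degree greater than $-D_2$, and all levels $\sigma$ are at most $\sigma^*$. In this range, by the choice of $b$, the homology of $X\{\alpha\le\sigma+2\}$ is the direct sum of the contributions of the $B_i$. For a homogeneous class $y\in H_\sigma$, define
\[
\theta(y)\in\bigoplus_{i\in\Z}\F u_i
\]
to be the sum of those $u_i$ for which the $B_i$--component of $\phi_*y$ is non-torsion.

The map $\theta$ is linear in each degree and is unchanged by $U$ and $V$. By (S2), $y$ is non-torsion exactly when the coordinates of $\theta(y)$ sum to $1$. Moreover,
\begin{equation}\label{eq: kernel}
\theta(y)=0\quad\Longrightarrow\quad U^{r+4}y=0 .
\end{equation}
Indeed, (b) gives $U^r\phi_*y=0$. Applying $\psi$ gives $U^rV^4y=0$, and $U^4$ factors through $V^4$.

\smallskip
\emph{Step 1: choosing a level.} Let $d(\sigma)$ be the highest degree of a non-torsion class in $H_\sigma$. For $|i|\le p_1$, let $d_i(\sigma)$ be the highest degree of a class with $\theta=u_i$. By (b) and the choice of $I$, for $\sigma\in I$ we have
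\begin{equation}\label{eq: heights}
\begin{aligned}
d_i(\sigma)&=2\sigma+m_i-2\ell i+O(1),\\
d(\sigma)&=2\sigma+\max_{i\in\Z}\,(m_i-2\ell i)+O(1).
\end{aligned}
\end{equation}
When $\sigma$ increases by $1$, each of these functions increases by $0$ or $2$. This follows from the maps $V\colon H_{\sigma-1}\to H_\sigma$ and $U\colon H_\sigma\to H_{\sigma-1}$. By \eqref{eq: heights}, the increase is $0$ at only $O(1)$ levels of $I$. Fix $\sigma\in I$ with
\begin{equation}\label{eq: jumps}
d(\sigma-1)<d(\sigma),\qquad d_j(\sigma-1)<d_j(\sigma),
\end{equation}
and fix $y\in H_\sigma$ of degree $d_j(\sigma)$ with $\theta(y)=u_j$.

\smallskip
\emph{Step 2: $\theta(F_\sigma y)=u_j$.} Let $z\in H_\sigma$ be a non-torsion class of degree $d(\sigma)$. By \eqref{eq: jumps}, $\gamma_\sigma z$ is torsion. Since $g$ is local, \eqref{eq: merge} shows that $F_\sigma z$ is non-torsion. As $H_\sigma$ has rank one, $F_\sigma y$ is non-torsion too. So the coordinates of $\theta(F_\sigma y)$ sum to $1$.

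For $i>j$ we have $h_i(\sigma)\le h_j(\sigma)-2\ell+O(1)$. By (b), the coordinate of $u_i$ vanishes for reasons of degree.

For $i<j$ we use $\beta$. Take a non-torsion cycle of highest degree in $B_j\{\alpha\le\sigma-2\}$, and let $y_0\in H_\sigma$ be the class of its image under $\psi$. It has $\theta(y_0)=u_j$, degree $d_j(\sigma)+O(1)$, and $L_2$--level at most $-qj$. By \eqref{eq: kernel}, $U^ky=U^{k'}y_0$ for some $k,k'=O(1)$. Hence $U^kF_\sigma y$ has $L_2$--level at most $-qj+5$. On the other hand, for $i<j$, every basis element of $B_i$ in our range of degrees has
\[
\beta\ge-qi-w(D_2)>-qj+5 .
\]
So these coordinates vanish as well, and $\theta(F_\sigma y)=u_j$.

\smallskip
\emph{Step 3: computing $\theta(g_*y)$.} Let $x\in B_j$ be a cycle that spans $H_{2-D_1}(B_j)$. By \eqref{eq: order}, $\hat gx$ lies in $B_{-p_1}\oplus\dots\oplus B_j$, and its last component is homologous to $\epsilon_jx$. The images of $y$ and $[\psi x]$ in $H_{\sigma'}$, for a common level $\sigma'\le\sigma^*-1$, both have $\theta=u_j$. By \eqref{eq: kernel}, they become equal after multiplication by powers of $U$, without leaving our range of degrees. Therefore
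\[
\theta(g_*y)=\epsilon_ju_j+\sum_{-p_1\le i<j}c_iu_i
\]
for some $c_i\in\F$.

\smallskip
\emph{Step 4: conclusion.} Suppose $\epsilon_j=0$. By \eqref{eq: merge} and Steps 2 and 3, the class $\gamma_\sigma y\in H_{\sigma-1}$ has degree $d_j(\sigma)$ and satisfies
\[
\theta(\gamma_\sigma y)=u_j+\sum_{-p_1\le i<j}c_iu_i .
\]
For these $i$, \eqref{eq: heights} gives $d_i(\sigma-1)\ge d_j(\sigma)+2\ell-O(1)$. So each such $u_i$ is realized by a class of $H_{\sigma-1}$ of degree $d_j(\sigma)$. Subtracting these classes leaves a class of that degree with $\theta=u_j$. This contradicts \eqref{eq: jumps}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: step}]
Let $|j|\le p_0$. Among the cells $E_i$ with $i\le j$, only $E_j$ maps to $B_j$. So by \eqref{eq: order}, the map
\[
v_*\colon H_{3-D_1}(E_j)\to H_{2-D_1}(B_j)
\]
intertwines the endomorphisms induced by $\hat g$. It is an isomorphism of one-dimensional spaces. By Lemma \ref{lem: anchor}, both endomorphisms are nonzero on these spaces.

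Filtered by $A_{K_0}$ alone, $B_j$ is equivalent to $C(Y_1,K_0,\spincs_j)$, and $E_j$ is equivalent to a complex \eqref{eq: As}. Both are $(D,e)$--rigid. The induced endomorphisms have shift at most $e$, and by the choice of $D_1$ they are defined to depth at least $D$. So they are isomorphisms on homology in all degrees greater than $-D_1$.

The cells with $|j|>p_0$ vanish in degrees at least $-D_0-1$. Filter the cone of $\hat g$ on $X_{\ge -D_1}$ by \eqref{eq: order}. Every subquotient is acyclic in degrees at least $-D_0$, and hence so is the cone. Thus $\hat g_*$ is surjective, and so bijective, in those degrees. In lower degrees $H_*(X)$ has no torsion, and $\hat g_*$ is bijective because $\hat g$ is local. Hence $f_*$ is an isomorphism, and $K$ is rigid.
\end{proof}

\section{Proof of the main theorem}\label{sec: proof}

A link $L\subset S^3$ is a \emph{generalized $L$--space link} if there are signs $\eta_i$ such that the surgery with integer coefficients $n_i$ is an $L$--space whenever all $\eta_in_i$ are large. Agol \cite[Theorem 4.2 and Corollary 4.3]{Agol} proved that every closed oriented three-manifold is a surgery on such a link. We allow the coefficients of that surgery to be rational.

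\begin{lemma}\label{lem: presentation}
For every rational homology sphere $Y$ there are a rational homology sphere $Z$ and a framed link $J_1\cup\dots\cup J_k\subset Z$ such that:
\begin{enumerate}
\item surgery on the link gives $Y$;
\item surgery on $J_1\cup\dots\cup J_t$ gives a rational homology sphere $Z_t$ for every $t$;
\item almost all members of the family $(Z,J_1\cup\dots\cup J_k)$ are $L$--spaces.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y$ as the surgery with rational coefficients $f_1,\dots,f_n$ on a generalized $L$--space link $L$. For a large integer $R$, the linking matrix is nonsingular throughout the real orthant $\{\eta_ix_i\ge R\}$, and the integer points of this orthant give $L$--spaces. So do its rational points. To see this, change one coefficient at a time, and apply \cite[Proposition 2.1]{OSlens} repeatedly between two consecutive integers.

Choose integers $r_i\ne f_i$ with $\eta_ir_i\ge R+1$, such that the surgery with coefficients $(f_1,\dots,f_i,r_{i+1},\dots,r_n)$ is a rational homology sphere for every $i$. This is possible because each of the relevant determinants is a polynomial in the $r$'s that is nonzero at $r=f$. Let $Z$ be the surgery with coefficients $r_i$.

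Expand $1/(r_i-f_i)$ as a continued fraction $c_1-1/(c_2-1/(\cdots))$, with $c_1\in\Z$ and all later entries at least $2$. Attach to $L_i$ a chain of unknots with these framings. The first is a meridian of $L_i$, and each later one is a meridian of the one before. Surgery on this chain changes $r_i$ to $f_i$.

Let the $J_t$ be the components of all the chains. List them chain by chain, and within each chain start at the end far from $L_i$. An incomplete chain only adds a lens space summand, so (1) and (2) hold. Now give all the $J_t$ coefficients that are infinite or large in absolute value. Each $r_i$ then changes by less than $1$, and lens space summands may split off. The result is an $L$--space, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Take the link of Lemma \ref{lem: presentation}, and let $\ZZ_t$ be the family $(Z_t,J_{t+1}\cup\dots\cup J_k)$, where $Z_0=Z$. In an $L$--space, $\HFm$ is $\F[U]$ in each spin$^c$ structure, so every knot is rigid. Thus the unknot is rigid in almost all members of $\ZZ_0$.

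The knot $J_t$ has nonzero self-linking number in $Z_{t-1}$, because $Z_t$ is a rational homology sphere. So Proposition \ref{prop: step} passes from $\ZZ_{t-1}$ to $\ZZ_t$. The only member of $\ZZ_k$ is $Y$.
\end{proof}

\section{Applications}\label{sec: applications}

\begin{proof}[Proof of Theorem \ref{thm: summand}]
Apply Theorem \ref{thm: main}, and then Proposition \ref{prop: stretch} to the family whose only member is $Y$. This gives a knot $K\subset Y$ whose complex is $(D,2g)$--rigid for some $D$.

Given $W$ and a surface as in the statement, glue them to their reverses along $Y'$. We obtain a homology cobordism $W\cup\overline W$ from $Y$ to itself, containing a cobordism of genus at most $2g$ from $K$ to itself. Decorate this surface so that its $w$--region is a strip joining the two ends.

By Zemke's grading formula \cite[Theorem 1.4]{ZemkeGradings}, the link cobordism map is an endomorphism of $C(Y,K)$ of shift at most $2g$. After the filtration is forgotten, it is the ordinary cobordism map $F_{\overline W}\circ F_W$, by \cite[Theorem C]{ZemkeLink}. It is local, since a homology cobordism induces an isomorphism on $\operatorname{HF}^\infty$ \cite{OSabs}.

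By $(D,2g)$--rigidity, this map is an isomorphism on $\HFm(Y)$ in degrees greater than $-D$. In lower degrees there is no torsion, so it is an isomorphism there too. It is therefore a homotopy equivalence of the free complex $\operatorname{CF}^-(Y)$. Thus $F_W$ has a left homotopy inverse over $\F[U]$, and the conclusion follows for every flavor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: determine}]
Apply Theorem \ref{thm: summand} with $g=0$. This gives the first statement, and shows that the right side of the formula is at least $\dim\HFa(Y)$. The opposite inequality holds because $(Y,K)\sim(Y,K)$. For the second statement, two finitely generated graded $\F[U]$--modules that are summands of each other are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: PL}]
Take $K$ from Theorem \ref{thm: summand}, and suppose it bounds an oriented PL surface of genus at most $g$ in a homology ball. We may assume that the surface is connected, and smooth away from finitely many cone points \cite[Theorem A.1]{HLL}. Remove a neighborhood of an arc in the surface that passes through these points. This leaves a smooth surface of the same genus in a homology cobordism from $Y$ to $S^3$. So $\HFa(Y)$ is a summand of $\HFa(S^3)=\F$, and $Y$ is an $L$--space, a contradiction.
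\end{proof}

\end{document}
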